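# On minimal fillings in symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** A compact Riemannian manifold is a minimal filling if its volume cannot be decreased without decreasing some distance between boundary points. Domains in Euclidean spaces and in negatively curved symmetric spaces are known to be minimal fillings. We prove that every compact domain in a simply connected symmetric space of nonpositive curvature is a strict minimal filling, whatever the rank and type of the space.

## 1. Introduction

Let $D$ be a compact Riemannian manifold with boundary. It is a *minimal filling* if $\operatorname{Vol}M\ge\operatorname{Vol}D$ for every compact Riemannian manifold $M$ with $\partial M=\partial D$ and $d_M\ge d_D$ on the boundary. It is a *strict* minimal filling if equality forces $M$ and $D$ to be isometric. These notions come from Gromov's filling volume [Gr83].

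**1.1 The filling conjectures.** Burago and Ivanov [BI10] conjectured that every simple manifold is a strict minimal filling. Croke and Katz [CK03, Conjecture 3.9] state the conjecture for compact domains in simply connected manifolds of negative curvature and dimension at least three, and raise the case of nonpositive curvature. See [Iv10] for a survey.

The Euclidean case follows from Besicovitch's inequality [Gr83]. The case of symmetric spaces of rank one rests on the barycenter method of Besson, Courtois and Gallot [BCG95]. Burago and Ivanov [BI10, BI13] treated metrics close to a flat or real hyperbolic metric, and Ruan [Ru22] treated metrics close to the other symmetric metrics of rank one. Connell and Farb obtained sharp Jacobian bounds for barycenters on products of rank one spaces of dimension at least three [CF03a]. Their bounds for irreducible spaces of higher rank [CF03b] are not sharp, and so do not give filling minimality.

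**1.2 Statements of main results.** We settle both conjectures for domains in symmetric spaces of nonpositive curvature.

**Main Theorem.** *Let $X$ be a simply connected symmetric space of nonpositive curvature and dimension $n\ge2$. Let $D\subset X$ be a compact connected domain with smooth boundary. Let $M$ be a compact connected Riemannian $n$-manifold, orientable or not, with $\partial M=\partial D$ and $d_M\ge d_X$ on $\partial D\times\partial D$. Then*
$$\operatorname{Vol}M\ge\operatorname{Vol}D .$$
*Equality holds only if there is an isometry $M\to D$ fixing the boundary.*

For a linear map $L$ between Euclidean spaces, put $J(L)=\sqrt{\det LL^T}$. Call $L$ *compressing* if $J(L)<1$ or $LL^T=I$. The Main Theorem follows from an extension theorem.

**Theorem 1.1.** *Let $X$ be a simply connected symmetric space of nonpositive curvature. Let $M$ be a compact connected Riemannian manifold of any dimension, $A\subset M$ a nonempty closed set, and $\iota:A\to X$ a $1$-Lipschitz map. Then $\iota$ extends to a proper, locally Lipschitz map $F:\Omega\to X$ on an open set $\Omega\supset A$, such that $dF$ is compressing almost everywhere.*

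**Remark 1.2.** The conjectures for nonsymmetric metrics are not addressed here. The map of Section 5 is not equivariant under the full isometry group, so we make no claim about entropy rigidity of compact quotients.

**1.3 Organization of the paper.** Section 2 fixes notation. Section 3 uses barycenters for rank one and for four small Grassmannians. Section 4 projects from a cone of positive matrices, which covers the complex groups, most classical families and three exceptional real forms. Section 5 slices a tube in a Hilbert sphere by normal spaces and proves a curvature criterion in the manner of Lawlor [La91]. Section 6 verifies the criterion for all remaining irreducible spaces, and Section 7 completes the proofs.

## 2. Busemann functions

In Sections 2–6, $X=G/K$ is irreducible, of noncompact type and of dimension $n$. Its base point is $o$, and $T_oX=\mathfrak p$. Theorem 1.1 is invariant under scaling, so we may normalize the metric freely. Let $2\rho$ be the sum of the positive restricted roots, with multiplicities.

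Choose a unit vector $\xi$ on an edge of the Weyl chamber. Let $\mathcal B=\operatorname{Ad}(K)\xi$, with its invariant probability measure $\lambda$. We identify $\mathcal B$ with a $G$-orbit at infinity, whose stabilizers are maximal parabolic subgroups. For $v\in\mathcal B$, let $b_v$ be the Busemann function of the ray $e^{tv}o$, with $b_v(o)=0$. Put
$$U_v=\big((\operatorname{ad}v)^2|_{\mathfrak p}\big)^{1/2},\qquad h=\operatorname{tr}U_v=\langle2\rho,\xi\rangle .$$
We use the following standard facts, and the root data in [He78]:
$$\nabla b_v(o)=-v,\qquad \nabla^2b_v(o)=U_v,\qquad \int v\,d\lambda=0,\qquad \int vv^Td\lambda=\frac In,$$
$$b_v(gx)=b_{g^{-1}v}(x)+b_v(go),\qquad g_*\lambda=e^{-hb_v(go)}\lambda .$$

Given $\iota:A\to X$, define
$$\phi_v(y)=\min_{a\in A}\big(b_v(\iota a)+d_M(a,y)\big).$$
This function is continuous in $(v,y)$ and $1$-Lipschitz in $y$, and it equals $b_v\circ\iota$ on $A$. For almost every $y$, the differential $d\phi_v(y)$ exists for almost every $v$. At such points dominated convergence justifies the differentiations below.

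The group $G$ acts on $C(\mathcal B)$ by $(g\phi)_v=\phi_{g^{-1}v}+b_v(go)$, and the map $x\mapsto b(x)$ is equivariant. When we estimate an equivariant map from $C(\mathcal B)$ to $X$, we may therefore assume that its value is $o$.

**Lemma 2.1.** *Let $L=\int w\otimes\zeta\,d\sigma$, where $\sigma\ge0$, the vectors $w$ lie in $\mathbb R^n$, and the covectors $\zeta$ satisfy $|\zeta|\le1$. Then $J(L)\le(\frac1n\int|w|\,d\sigma)^n$. Equality implies that $LL^T$ is scalar.*

**Proof.** The sum of the singular values of $L$ is at most $\int|w|\,d\sigma$. Apply the AM–GM inequality. $\Box$

We also need the noncompact Grassmannians over $\mathbb F=\mathbb C,\mathbb H$. Put $d=\dim_{\mathbb R}\mathbb F$. Here $\mathfrak p=\mathbb F^{p\times q}$, and we take $\mathcal B=\{ab^*:|a|=|b|=1\}$. For $v=ab^*$, let $R_vZ=aa^*Z$ and $C_vZ=Zbb^*$. Then
$$U_v=R_v+C_v-2vv^T,\quad h=d(p+q)-2,\quad |2\rho|^2=\sum_{i=0}^{p-1}(h-2di)^2\quad(p\le q).\tag{2.1}$$

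## 3. Barycenters

We use a weighted barycenter of the kind introduced in [BI13]. Let $F(y)$ minimize
$$x\mapsto\int e^{2b_v(x)-(h+2)\phi_v(y)}d\lambda .$$
This function is proper and has positive definite Hessian. The construction is equivariant, so $F$ extends $\iota$ to all of $M$.

Suppose $F(y)=o$. Let $\sigma$ be the probability measure proportional to $e^{-(h+2)\phi_v(y)}\lambda$, and put
$$H=n\int vv^Td\sigma,\qquad Q=\frac n{h+2}\int(2vv^T+U_v)\,d\sigma .$$
Implicit differentiation gives $Q\,dF=-n\int v\otimes d\phi_v\,d\sigma$. Lemma 2.1, applied to $H^{-1/2}Q\,dF$, yields
$$J(dF)\le\frac{\sqrt{\det H}}{\det Q}.\tag{3.1}$$
If $H=Q=I$, the same lemma shows that $dF$ is compressing. Note that $\operatorname{tr}H=n$, so $\det H\le1$, with equality only for $H=I$.

The rank one case is essentially known [BCG95, BI13, Ru22]. We include it in the form needed for products.

**Proposition 3.1.** *Theorem 1.1 holds in rank one.*

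**Proof.** Normalize the curvature to be $-1$ in the real case and to range over $[-4,-1]$ otherwise. Let $E_v$ be the projection onto the real, complex, quaternionic or Cayley line through $v$, of dimension $d$. Then
$$2vv^T+U_v=I+E_v,\qquad 3E_v=(\operatorname{ad}v)^2+4vv^T-|v|^2I .$$
The second formula shows that $E_v/d=\Lambda(vv^T)$ for a linear map $\Lambda$. This map is positive and preserves traces, and it is unital by $K$-equivariance. The spectrum of $\Lambda(H)$ is thus a doubly stochastic image of that of $H$, so $\det\Lambda(H)\ge\det H$.

Since $Q=(nI+d\Lambda(H))/(n+d)$ and $n\ge2d$, we get $\det Q\ge(\det H)^{1/3}$. Hence $J(dF)\le(\det H)^{1/6}$, and $J(dF)=1$ forces $H=Q=I$. $\Box$

**Lemma 3.2.** *Let $q\in\{3,4\}$, $\gamma=q/(q+2)$, $\gamma'=1-\gamma$ and $0<w\le1$. Put $\beta(t)=\gamma^2w^2+2\gamma\gamma't+\gamma'^2t^2$. If*
$$0<r_j\le t_j,\qquad \sum_{j=1}^qt_j=q,\qquad \sum_{j=1}^qr_j\le qw,$$
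*then $\prod r_j\le\prod\beta(t_j)$. Equality forces $w=t_1=\dots=t_q=1$.*

**Proof.** By decreasing $w$ we may assume $\sum r_j=qw$. If $w=1$, use $\beta(t)\ge t^{2\gamma'}$ and $\prod t_j\le1$.

Let $w<1$. The polynomial $\beta$ has negative real roots, so $\log\beta$ is concave for $t>0$. It therefore suffices to treat a vertex of the simplex of admissible $(t_j)$, say $t_j=r_j$ for $j<q$.

Write the mean of $r_1,\dots,r_{q-1}$ as $ws$, and write $r_q=w\tau$. Then $(q-1)s+\tau=q$, so $N:=s^{q-1}\tau\le1$. The function $t/\beta(t)$ is concave up to its maximum point $qw/2$, and $ws\le qw/2$. Applying Jensen's inequality to its concave envelope gives
$$\prod_{j<q}\frac{r_j}{\beta(r_j)}\le\Big(\frac{ws}{\beta(ws)}\Big)^{q-1}.$$
With $z=1/w-1>0$, it remains to prove
$$(u+2\gamma\gamma'sz)^{q-1}(l_0+l_1z+l_2z^2)>N(1+z)^q,$$
where
$$u=(\gamma+\gamma's)^2,\quad l_0=(\gamma+\gamma'\tau)^2,\quad l_1=4\gamma^2+6\gamma\gamma'\tau,\quad l_2=8\gamma^2 .$$
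We compare coefficients. Let $c_k$ be the coefficient of $z^k$ on the left. Then $c_0\ge N^{2\gamma'}\ge N$ and $c_{q+1}>0$.

For $q=3$ we have $u\ge\max(0.36,\,0.9\sqrt s,\,0.96s)$, $l_0\ge0.96\tau$, $l_1=1.44(1+\tau)$ and $s\ge\frac89N$. Hence
$$c_1\ge2.33\sqrt N+0.88N\ge3N,\quad c_2\ge2.33s+1.32N\ge3N,\quad c_3\ge0.99s+0.33N\ge N .$$

For $q=4$ we have
$$u^3\ge s^2,\quad u^2\ge0.936s,\quad u\ge\max(\tfrac49,\tfrac12s\tau),\quad l_0\ge\tau^{2/3},\quad l_1\ge2.77\tau^{2/3}.$$
Also $s^2\tau^{2/3}\ge N$ and $s^2\ge\frac34N$. Hence
$$c_1=u^3l_1+\tfrac43su^2l_0\ge4N,\qquad c_2\ge u^3l_2+\tfrac43su^2l_1\ge6N,$$
$$c_3\ge\tfrac43su^2l_2+\tfrac{16}{27}us^2l_1\ge4N,\qquad c_4\ge\tfrac{16}{27}us^2l_2\ge N.\qquad\Box$$

**Proposition 3.3.** *Theorem 1.1 holds for $\mathfrak{su}(2,q)$ and $\mathfrak{sp}(2,q)$ with $q=3,4$.*

**Proof.** Diagonalize $2\int aa^*d\sigma$ and $q\int bb^*d\sigma$, with eigenvalues $s_i$ and $t_j$. By (2.1), $Q$ has the eigenvalues $\gamma s_i+\gamma't_j$, each $d$ times. Thus $\det Q=\prod\beta(t_j)^d$, with $w=\sqrt{s_1s_2}\le1$.

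Put $h_{ij}=2q\int|a_i|^2|b_j|^2d\sigma$ and $r_j=\sqrt{h_{1j}h_{2j}}$. Hadamard's inequality and AM–GM give $\sqrt{\det H}\le\prod r_j^d$. Since $\sum_ih_{ij}=2t_j$ and $\sum_jh_{ij}=qs_i$, we have $r_j\le t_j$ and $\sum r_j\le qw$. Lemma 3.2 and (3.1) give $J(dF)\le1$. Equality forces $Q=I$, and then $H=I$. $\Box$

## 4. Projections from positive matrices

Let $V$ be a nontrivial real representation of $G$, with $K$ acting orthogonally and $\mathfrak p$ acting symmetrically. Give $\mathfrak p$ the metric $\operatorname{tr}Z^2$, and let $P$ be the orthogonal projection of matrices onto $\mathfrak p$. Assume that $\mu\xi$, with $\mu>0$, is a restricted weight of maximal length. Every unit $Z\in\mathfrak p$ then has eigenvalues at most $\mu$, so
$$|PW|\le\mu\operatorname{tr}W\qquad\text{for all }W\ge0.\tag{4.1}$$

Let $\Pi_v$ be the projection onto the $\mu$-eigenspace of $v\in\mathcal B$, and assume $\int\Pi_v\,d\lambda>0$. The Iwasawa decomposition gives $g\Pi_{g^{-1}v}g^T=e^{-2\mu b_v(go)}\Pi_v$. Put
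$$\kappa=h+2\mu,\qquad \sigma=e^{-\kappa\phi_v}\lambda,\qquad S(\phi)=\int\Pi_v\,d\sigma .$$
Then $S(g\phi)=gS(\phi)g^T$.

Mostow's theorem [Mo55] states that $(Z,Y)\mapsto e^Ze^Ye^Z$ is a diffeomorphism from $\mathfrak p\times\mathfrak p^\perp$ onto the positive definite matrices, where $\mathfrak p^\perp$ is taken among symmetric matrices. The resulting map $\pi(S)=e^Zo$ is equivariant. Therefore $F(y)=\pi(S(\phi(y)))$ extends $\iota$ to all of $M$.

Suppose $F(y)=o$, so that $S=e^Y$ with $PY=0$. We differentiate $P\log(e^{-Z}Se^{-Z})=0$, using
$$D\log_S(W)=\int_0^\infty(S+c)^{-1}W(S+c)^{-1}dc .$$
With $\chi(t)=\frac t2\coth\frac t2$, we have $D\log_S(ZS+SZ)=2\chi(\operatorname{ad}Y)Z$. Hence
$$\mathcal K\,dF=-\int w_v\otimes d\phi_v\,d\sigma,\qquad \mathcal K=P\chi(\operatorname{ad}Y)|_{\mathfrak p}\ge I,\qquad w_v=\tfrac\kappa2PD\log_S(\Pi_v).\tag{4.2}$$

**Proposition 4.1.** *Theorem 1.1 holds for all complex simple Lie algebras, for $\mathfrak e_{6(6)}$ and $\mathfrak e_{7(7)}$, and for the simple algebras of rank at least two in the families*
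$$\mathfrak{sl}(r,\mathbb R),\ \ \mathfrak{sl}(r,\mathbb H),\ \ \mathfrak{sp}(2r,\mathbb R),\ \ \mathfrak{so}^*(2r),\ \ \mathfrak{so}(p,q),\ \ \mathfrak{su}(p,p),\ \ \mathfrak{sp}(p,p).$$

**Proof.** Suppose that $\int\Pi_v\,d\lambda$ is scalar. Since $D\log_S(\Pi_v)\ge0$ and $D\log_S(S)=I$, (4.1) gives
$$\int|w_v|\,d\sigma\le\tfrac12\kappa\mu\dim V .$$
To evaluate the constant, take $\phi=b$ on $X$, so that $F$ is the identity. At $o$ the matrix $S$ is scalar, and $P\Pi_v=\mu(\operatorname{tr}\Pi_v)v$. Taking traces in (4.2) gives $\frac12\kappa\mu\dim V=n$. Lemma 2.1 and $\mathcal K\ge I$ now show that $dF$ is compressing.

It remains to choose $V$ so that the average is scalar. In each of the following cases $\xi$ lies on an edge of the chamber.

- For a complex algebra, take a fundamental representation. For $\mathfrak{sl}$, $\mathfrak{sp}(2r,\mathbb R)$ and $\mathfrak{so}^*(2r)$, take the standard one. For $\mathfrak e_{6(6)}$ and $\mathfrak e_{7(7)}$, take those of dimensions $27$ and $56$. Each is $K$-irreducible over its natural field, so Schur's lemma applies.
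- For signature $(p,p)$ over $\mathbb R$, $\mathbb C$ or $\mathbb H$, take the standard representation. Then $\Pi_v$ projects onto the line through $(a,b)$, where $a$ and $b$ are independent uniform unit vectors.
- For $\mathfrak{so}(p,q)$ with $p<q$, take a Clifford module with orthogonal generators $e_1,\dots,e_p$ of square $1$ and $f_1,\dots,f_q$ of square $-1$. Then $\xi$ is proportional to $\sum_{i\le p}e_if_i$, and $\Pi_\xi=\prod_{i\le p}\frac12(1+e_if_i)$. Averaging over $\operatorname{Spin}(q)$ removes all nonconstant terms, because $\Lambda^k\mathbb R^q$ has no invariant vector for $0<k<q$. $\Box$

For the split form of $G_2$ we use a representation in which the average is not scalar. The resulting loss is recovered from $\det\mathcal K$.

**Proposition 4.2.** *Theorem 1.1 holds for $\mathfrak g_{2(2)}$.*

**Proof.** Take $V=V_+\oplus V_-=\operatorname{Im}\mathbb H\oplus\mathbb H$. Put
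$$Z_C^\pm=\frac1{\sqrt2}\begin{pmatrix}0&C\\ \pm C^T&0\end{pmatrix}.$$
The space $\mathfrak p$ consists of the $Z_C^+$ with $C$ in the kernel of the multiplication $\operatorname{Im}\mathbb H\otimes\mathbb H\to\mathbb H$. Here $n=8$, $\mu^2=\frac13$ and $\kappa=7\mu$. Write $\operatorname{tr}_\pm$ for the traces of the diagonal blocks. Since $v$ is off-diagonal, $\operatorname{tr}_+\Pi_v=\operatorname{tr}_-\Pi_v$, and so $\operatorname{tr}_+S=\operatorname{tr}_-S$.

Multiplying the diagonal blocks of $W\ge0$ by $\theta$ and $\theta^{-1}$ preserves both positivity and $PW$. Thus, for any positive function $\theta(c)$, (4.1) and (4.2) give
$$J(dF)\le\frac{(7\mathcal N/48)^8}{\det\mathcal K},\qquad \mathcal N=\int_0^\infty(\theta\operatorname{tr}_++\theta^{-1}\operatorname{tr}_-)\big(S(S+c)^{-2}\big)dc.\tag{4.3}$$

*Step 1: two averages.* Let $Y$ have diagonal blocks $Y_\pm$ and off-diagonal block $O$. Let $\bar y_\pm$ be the means, and $\sigma_1^2,\sigma_2^2$ the variances, of the eigenvalues of $Y_+,Y_-$. Put
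$$\Delta=\bar y_+-\bar y_-,\qquad \sigma_3^2=\tfrac14|O|^2,\qquad \varrho^2=\Delta^2+\sigma_1^2+\sigma_2^2+\sigma_3^2 .$$
Summing over an orthonormal basis of the kernel, we have
$$\tfrac18\sum|[Y,Z_C^+]|^2=\varrho^2,\qquad \tfrac18\sum|[Y,Z_C^-]|^2=\varrho^2+\tfrac83\sigma_3^2.\tag{4.4}$$
Indeed, the off-diagonal blocks of the commutators contribute $\Delta^2+\sigma_1^2+\sigma_2^2$, by Schur's lemma. For the diagonal blocks, use $PY=0$ and the action of $K$ to arrange $O=\omega(0\,|\,I_3)$. Then $\sigma_3^2=\frac34\omega^2$. The kernel has a basis consisting of five traceless symmetric matrices on $\operatorname{Im}\mathbb H$ and the three cyclic permutations of $(2i\otimes1-j\otimes k+k\otimes j)/\sqrt6$. These two types contribute $0$ and $2\omega^2$ for the sign $+$, and $4\omega^2$ and $\frac23\omega^2$ for the sign $-$.

The traceless part of $Y$ has squared norm $\frac{12}7\Delta^2+3\sigma_1^2+4\sigma_2^2+8\sigma_3^2$. Therefore $\|\operatorname{ad}Y\|\le4\varrho$.

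*Step 2: $\varrho^2\ge0.135$.* The choice $\theta=2/\sqrt3$ makes the numerator in (4.3) equal to $(49/48)^4<1.086$. We have $\chi(t)\ge1+t^2/12-t^4/720$. When $\varrho^2=0.135$, it follows that
$$\det\mathcal K\ge1+\operatorname{tr}(\mathcal K-I)\ge1+8\varrho^2\Big(\frac1{12}-\frac{16\varrho^2}{720}\Big)>1.0867 .$$
Since $\mathcal K$ increases along rays in $Y$, we get $J(dF)<1$ throughout this range.

*Step 3: $\varrho^2\le0.135$.* Put
$$\delta=\log\tfrac43,\qquad \eta=\Delta-\delta,\qquad \Sigma=\eta^2+\sigma_1^2+\sigma_2^2+\sigma_3^2 .$$
Let $x_\pm$ have the spectral distribution of $Y-\bar y_\pm$ with respect to $\operatorname{tr}_\pm/\dim V_\pm$. These variables have mean zero, and
$$\mathbb Ex_+^2=\sigma_1^2+\tfrac43\sigma_3^2,\qquad \mathbb Ex_-^2=\sigma_2^2+\sigma_3^2,$$
$$|x_\pm|\le|\Delta|+\max(\sqrt2\sigma_1,\sqrt3\sigma_2)+\tfrac2{\sqrt3}\sigma_3<0.85 .$$
On this interval $0.38x^2\le e^x-1-x\le0.68x^2$. The equality of the two traces of $S$ gives
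$$-\eta=\log\mathbb Ee^{x_+}-\log\mathbb Ee^{x_-}\le0.68\,\mathbb Ex_+^2-0.37\,\mathbb Ex_-^2\le0.68\sigma_1^2+0.54\sigma_3^2.\tag{4.5}$$

We first bound the numerator. Choose $\theta(c)=(\frac43t+c)/(t+c)$, where $\log t=\bar y_-+\eta/2$. The identity
$$\int_0^\infty\frac{e^x\,dc}{(1+c)(e^x+c)^2}=\frac12-\chi'(x)$$
gives
$$\mathcal N=7-\mathbb E\chi'(\delta+\tfrac\eta2+x_+)-\mathbb E\chi'(\delta+\tfrac\eta2-x_-).$$
The same identity shows that $\chi''$ is the convolution square of $e^x/(1+e^x)^2$. Hence $0<\chi''\le\frac16$ and $|\chi'''|<\frac1{10}$. Put $\mathcal N_0=7-2\chi'(\delta)=\frac{48}7\chi(\delta)=24\delta$. Taylor's formula gives
$$\log\frac{\mathcal N}{\mathcal N_0}\le-\frac{\chi''(\delta)}{\mathcal N_0}\eta+0.00725\big(\Sigma+\tfrac43\sigma_3^2\big).\tag{4.6}$$

For the denominator, use
$$f(u):=\log\chi(\sqrt u)=\sum_{j\ge1}(-1)^{j-1}\log\Big(1+\frac u{j^2\pi^2}\Big).$$
We have $-\pi^{-4}\le f''\le0$, so $k:=f'(\delta^2)$ lies in $[0.0824,\frac1{12}]$. Put $\mathcal D=(\operatorname{ad}Y)^2-\delta^2$. Jensen's inequality in an eigenbasis of $\mathcal K$, together with (4.4), gives
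$$\tfrac18\log\det\mathcal K\ge\log\chi(\delta)+k(2\delta\eta+\Sigma)-\frac1{2\pi^4}\cdot\frac18\sum|\mathcal DZ_C^+|^2.\tag{4.7}$$
With $Y'=Y-\operatorname{diag}(\delta I_3,0)$, we have
$$\mathcal DZ_C^+=[Y,[Y',Z_C^+]]+\delta[Y',Z_C^-].$$
Apply (4.4) to $Y'$, and use $\|\operatorname{ad}Y\|\le1.47$. By Cauchy–Schwarz, the term subtracted in (4.7) is at most $0.0159\Sigma+0.007\sigma_3^2$.

Finally, $0<\chi''(\delta)/\mathcal N_0+2\delta k\le0.0721$. Combining (4.3) and (4.5)–(4.7), we obtain
$$\tfrac18\log J(dF)\le0.0721(0.68\sigma_1^2+0.54\sigma_3^2)+0.0167\sigma_3^2-0.0592\Sigma\le-0.003\Sigma .$$
If $J(dF)=1$, then $\Sigma=0$, so $\mathcal K$ is scalar. Lemma 2.1 then gives $dF\,dF^T=I$. $\Box$

## 5. Normal slices and a curvature criterion

Following [BCG95], map $X$ equivariantly to the unit sphere of $L^2(\mathcal B,\lambda)$ by $\Psi(x)=e^{-hb(x)/2}$. Scale the metric so that $h=2\sqrt n$. Then $\Psi$ is an isometric immersion, and
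$$\nabla^2\Psi(o)=nT_v,\qquad T_v=vv^T-\tfrac2hU_v .$$
Since $\operatorname{tr}T_v=-1$, the immersion is minimal in the sphere. For a traceless symmetric operator $S$ on $\mathfrak p$, its second fundamental form is $\mathrm{II}(S)=n\langle S,T_v\rangle$. Put
$$\alpha=\max\{\|\mathrm{II}(S)\|:\operatorname{tr}S=0,\ |S|=1\},\qquad r=n\Big(\frac{|2\rho|^2}{h^2}-1\Big).$$
Every shape operator in a unit normal direction is traceless and has Hilbert–Schmidt norm at most $\alpha$.

**Proposition 5.1.** *Theorem 1.1 holds for $X$ if*
$$r\ge\max(n/5,\ 2.2\alpha^2),\qquad n+r\ge\max(28,\ 6\alpha^2).\tag{5.1}$$

Lawlor's criterion [La91] projects a normal wedge onto a minimal cone and then pushes it toward the vertex. A projection followed by a contraction also appears in [BI10, BI13]. Here we push along a flow which contracts volume exponentially, and the boundary of the tube goes to infinity. We first show that the normal slices are disjoint.

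**Lemma 5.2.** *Let $\vartheta_0<\pi/4$ and $\alpha\tan\vartheta_0<1$. Every unit vector $f$ at angular distance less than $\vartheta_0$ from $\Psi(X)$ has a unique nearest point $\Psi(\pi f)$, and $\pi$ is smooth. Moreover, $\pi$ is bounded on subsets of this tube which are relatively compact in the sphere.*

**Proof.** For a unit $Z\in\mathfrak p$, the function $b_v(e^{tZ}o)+b_v(e^{-tZ}o)$ is even and convex in $t$. Its second derivative at $0$ is analytic in $v$, nonnegative and not identically zero. It is therefore positive for almost every $v$. Consequently $\langle\Psi(x),\Psi(x')\rangle$ has negative derivative as $x'$ moves along a ray from $x$, and it tends to $0$. The convergence is uniform in the direction, by Dini's theorem.

Fix $\vartheta_1\in(\vartheta_0,\pi/4)$ with $\alpha\tan\vartheta_1<1$. For $\|f\|\le1$, put $u_f=\langle f,\Psi\rangle$. By the previous paragraph, the sets $\{u_f\ge\cos\vartheta_1\}$ have uniformly bounded diameter. This gives the existence of nearest points and the last assertion.

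Along unit speed geodesics, $u_f''\le-u_f+\alpha\sqrt{1-u_f^2}$. So critical points with value at least $\cos\vartheta_0$ are nondegenerate maxima, and any two are at distance at least $\vartheta_1-\vartheta_0$.

Suppose some $u_f$ has two such critical points $x\ne x'$. We argue as in Klingenberg's lemma. Choose $(f,x,x')$ to maximize the smaller critical value. The maximum is attained, by homogeneity and weak compactness, and it has $\|f\|=1$. The two critical values depend smoothly on $f$, with gradients $\Psi(x)$ and $\Psi(x')$. If $f$ were outside the span of these vectors, rotating it toward that span would increase both values.

Hence $f=s\Psi(x)+t\Psi(x')$, say with $t\ne0$. Then $x$ is a critical point of $\langle\Psi(x'),\Psi(\cdot)\rangle$, which contradicts the first paragraph. Smoothness follows from the implicit function theorem. $\Box$

**Lemma 5.3.** *Let $0.275\le a\le0.41$, $\nu\le1-2.2a^2$ and $c^2\ge28$. Put*
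$$\psi(x)=\frac{(1+a)x}{1+ax},\qquad p(x)=e^{-\nu x^2/2}(1-ax)e^{ax}.$$
*Define $x_0$ by $\psi(x_0)=\pi/2$. Then $x_0<2.06$, and for $0<x<x_0$,*
$$-\frac{p'}p\cot\psi+\psi'<\frac2{(1+ax)\sqrt{1+x^2/c^2}}.\tag{5.2}$$

**Proof.** We have $\psi/x=1+a-a\psi$, which gives the bound on $x_0$. Multiply (5.2) by $\psi/x$ and use $(1+s)^{-1/2}\ge1-s/2$. It then suffices to prove
$$\Big(1-1.2a^2+\frac{a^3\psi}{1+a-2a\psi}\Big)\psi\cot\psi<\Big(1-\frac{a\psi}{1+a}\Big)\big(1-a^2(1-\psi)^2\big)-\frac{\psi^2}{28(1+a)} .$$
In our range,
$$\psi\cot\psi\le1-\tfrac13\psi^2\le\tfrac32(1+a-2a\psi),\qquad 1-3a+\tfrac32a^2\le0.845-2a .$$
Expanding, we find that the right side minus the left side is at least
$$E=a^2u(\psi)-0.845a\psi+0.305\psi^2,\qquad u(\psi)=0.2+2\psi-2\psi^2+0.2\psi^3 .$$

For $\psi\le0.27$ we have $u\ge0.2+1.46\psi$, so $E\ge0.2a^2-0.444a\psi+0.305\psi^2>0$. For $0.27\le\psi\le0.8$ we have $u\ge0.59$, and $0.845^2<4\cdot0.59\cdot0.305$. For $\psi\ge0.8$ we have $u\le0.63$, so $E$ decreases in $a$. At $a=0.41$ it exceeds $0.2a^2(1-\psi)^2(1+\psi)\ge0$. $\Box$

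**Proof of Proposition 5.1.** In our normalization $c:=|\rho|$ satisfies $c^2=n+r$. Put $\nu=n/c^2$ and $a=\max(\alpha/c,\,0.275)$. By (5.1), Lemma 5.3 applies. Lemma 5.2 then applies with $\tan\vartheta_0=x_0/c$.

Let $Z$ be the negative gradient of a Busemann function in the direction $\rho$, and let $\Phi_t$ be its flow. Then $|Z|=1$ and $\operatorname{div}Z=-2c$. For $f$ at distance $\vartheta<\vartheta_0$ from $\Psi(X)$, put $x=c\tan\vartheta$ and define
$$\mathcal R(f)=\Phi_{\tau(\vartheta)}(\pi f),\qquad e^{-2c\tau(\vartheta)}=p(x)\cos\psi(x).$$

Let $\vartheta>0$, and write $f=\cos\vartheta\,\Psi(\pi f)+\sin\vartheta\,N$ with $N$ a unit normal. Put $Q=\cos\vartheta\,I-\sin\vartheta\,A_N$, where $A_N$ is the shape operator. The component of a variation of $f$ tangent to $\Psi(X)$ is $Q\,d\pi$, and it is orthogonal to the unit vector $\nabla\vartheta$. Hence
$$J(d\mathcal R)=\frac{e^{-2c\tau}}{\det Q}\sqrt{1+\tau'(\vartheta)^2|QZ|^2}.$$

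The series for $\log\det$, with $\operatorname{tr}A_N=0$, gives
$$\det Q\ge\cos^n\vartheta\,(1-ax)e^{ax}\ge p(x).$$
Also $|QZ|\le(1+ax)\cos\vartheta$, and
$$2\tau'(\vartheta)=\sec^2\vartheta\,\big(-p'/p+\psi'\tan\psi\big).$$
By (5.2), $0\le\tau'|QZ|<\tan\psi$. Therefore $J(d\mathcal R)<1$. At $\vartheta=0$, the map $d\mathcal R$ is the orthogonal projection onto the tangent space of $\Psi(X)$.

Now put $f(y)=e^{-h\phi(y)/2}/\|e^{-h\phi(y)/2}\|$. Since $|d\phi_v|\le1$, we have $\|df\|_{HS}^2\le h^2/4=n$. Let $\Omega$ be the preimage of the tube, and put $F=\mathcal R\circ f$. This map extends $\iota$, and AM–GM shows that $dF$ is compressing.

If $y\in\Omega$ tends to a point outside $\Omega$, then $\pi f(y)$ stays bounded while $\tau\to\infty$. The flow lines of $Z$ are unit speed geodesics, so $F(y)\to\infty$. Thus $F$ is proper. $\Box$

## 6. The second fundamental forms

We use the following consequence of Schur's lemma. Suppose the traceless part of $T_v$ is $\sum T_i$, with $T_i$ in pairwise inequivalent irreducible real $K$-modules $W_i$. Then
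$$\alpha^2=\max_i\frac{n^2|T_i|^2}{\dim W_i}.\tag{6.1}$$

**Proposition 6.1.** *Condition (5.1) holds for $\mathfrak{su}(p,q)$ and $\mathfrak{sp}(p,q)$ when $2\le p<q$ and $p+q\ge7$.*

**Proof.** Put $R_0=R_v-I/p$, $C_0=C_v-I/q$ and $W=vv^T-R_vC_v/d$. By (2.1), the traceless part of $T_v$ is
$$\frac{h+4-2dq}{hdq}R_0+\frac{h+4-2dp}{hdp}C_0+\Big(1+\frac4h\Big)\Big(\frac1dR_0C_0+W\Big).$$
The operators $R_0$, $C_0$ and $R_0C_0$ lie in $\operatorname{Herm}_0(p)$, $\operatorname{Herm}_0(q)$ and their tensor product. Here $\dim\operatorname{Herm}_0(p)=(p-1)(dp+2)/2$ and $|R_0|^2=dq(1-1/p)$.

The operator $W$ has $|W|^2=1-1/d$. It lies in $S^2\mathbb C^p\otimes S^2\overline{\mathbb C^q}$ when $d=2$, and in the real form of $S^2\mathbb C^{2p}\otimes S^2\mathbb C^{2q}$ when $d=4$. The first two quantities in (6.1) are
$$\frac{2n}{dp+2}\Big(\frac{d(q-p)-2}h\Big)^2,\qquad \frac{2n}{dq+2}\Big(\frac{d(q-p)+2}h\Big)^2 .$$
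The third is smaller than the fourth, which is
$$\Big(1+\frac4h\Big)^2\frac{4pq}{(p+1)(q+1)}\quad(d=2),\qquad \Big(1+\frac4h\Big)^2\frac{12pq}{(2p+1)(2q+1)}\quad(d=4).$$

Put $\theta=1-2d/h\in[\frac23,1)$. By (2.1), $r\ge n\theta^2\ge4n/9$. Since $n\ge20$, we get $n+r>28$. The first two quantities are at most $n\theta^2/3$, which is at most $\min(r/3,\,(n+r)/6)$.

The fourth quantity is at most $4.31$, because $p+q\ge7$ and $pq/((p+1)(q+1))\le(p+q)^2/(p+q+2)^2$. This proves (5.1) when $n\ge24$. The only other case is $\mathfrak{su}(2,5)$, where the fourth quantity is less than $3.96$ and $r=80/9$. $\Box$

**Proposition 6.2.** *For a suitable $\xi$, condition (5.1) holds for $\mathfrak f_{4(4)}$, $\mathfrak e_{6(2)}$, $\mathfrak e_{6(-26)}$, $\mathfrak e_{7(-5)}$, $\mathfrak e_{8(8)}$ and $\mathfrak e_{8(-24)}$.*

**Proof.** The restricted root systems are $A_2$, $F_4$ and $E_8$. Their only quartic Weyl invariants are multiples of $|Z|^4$. By Chevalley's restriction theorem, $\|\mathrm{II}(Z,Z)\|^2=k^2|Z|^4$ for a constant $k$.

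Let $(e_i)$ be an orthonormal basis, with sectional curvatures $K_{ij}$. Polarization and the Gauss equation give, for $i\ne j$,
$$\langle\mathrm{II}(e_i,e_i),\mathrm{II}(e_j,e_j)\rangle=\tfrac13(k^2+2K_{ij}-2).$$
For a traceless $S=\sum s_ie_ie_i^T$, it follows that
$$\|\mathrm{II}(S)\|^2=\tfrac23\Big((k^2+1)|S|^2+\sum_{i\ne j}s_is_jK_{ij}\Big).$$

The last sum is the quadratic form of $-\sum_l\operatorname{ad}k_l\otimes\operatorname{ad}k_l$ on $\mathfrak p\otimes\mathfrak p$, where $(k_l)$ is an orthonormal basis of $\mathfrak k$. By the Casimir formula, the largest eigenvalue of this operator is the squared length of the highest weight of the irreducible $\mathfrak k$-module $\mathfrak p_{\mathbb C}$. That weight is the restriction of a root of $\mathfrak g_{\mathbb C}$.

We record the root data in the metric for which the long roots of $\mathfrak g_{\mathbb C}$ have squared length $2$. Let $-\epsilon$ be the Ricci curvature in that metric. Passing to the metric of Section 5 multiplies curvatures by $m=4n/h^2$. Minimality determines $k$, and we obtain
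$$k^2=\frac{2(n-1+m\epsilon)}{n+2},\qquad \alpha^2\le\tfrac23(k^2+1+2m).$$

Take $\xi$ along the highest short root for $\mathfrak f_{4(4)}$, along a fundamental weight for $\mathfrak e_{6(-26)}$, and along the highest restricted root otherwise. The values are as follows.

| $\mathfrak g$ | $n$ | $\lvert2\rho\rvert^2$ | $h^2$ | $\epsilon$ | $\alpha^2\le$ | $r\ge$ |
|---|---|---|---|---|---|---|
| $\mathfrak f_{4(4)}$ | 28 | 156 | 121 | 9 | 3.48 | 8.09 |
| $\mathfrak e_{6(2)}$ | 40 | 312 | 242 | 12 | 3.04 | 11.5 |
| $\mathfrak e_{6(-26)}$ | 26 | 256 | 192 | 12 | 2.89 | 8.66 |
| $\mathfrak e_{7(-5)}$ | 64 | 792 | 578 | 18 | 2.70 | 23.6 |
| $\mathfrak e_{8(-24)}$ | 112 | 2424 | 1682 | 30 | 2.42 | 49.4 |
| $\mathfrak e_{8(8)}$ | 128 | 2480 | 1682 | 30 | 2.47 | 60.7 |

Each row satisfies (5.1). $\Box$

**Proposition 6.3.** *For a suitable $\xi$, condition (5.1) holds for $\mathfrak e_{6(-14)}$ and $\mathfrak e_{7(-25)}$.*

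**Proof.** We list the values for the two spaces in this order. They are Hermitian, with $n=32,54$. In coordinates where the long restricted roots are $\pm2e_i$, we have $2\rho=(22,10)$ and $(34,18,2)$. Take $\xi=e_1$. Then $h=22,34$ and $r>6.61,\ 15.3$.

Let $v'=iv$, and put $C=vv^T+v'v'^T$ and $W=vv^T-v'v'^T$. We have $U_v=2v'v'^T+E$, where $E$ is a complex-linear projection of real rank $h-2$, orthogonal to $C$. Thus
$$T_v=\Big(\frac12+\frac2h\Big)W+T',\qquad T'=\Big(\frac12-\frac2h\Big)C-\frac2hE,\qquad |T'|^2=\frac12 .$$

The vector $v$ is a highest weight vector of the complex $K$-module $\mathfrak p$. So $W$ lies in its Cartan square, of real dimension $252$ or $702$. Since $|W|^2=2$, it contributes less than $2.84$ to (6.1).

The traceless Hermitian operators decompose as $45+210$ and $78+650$. The larger summand contributes at most $32^2/420$ or $54^2/1300$, both less than $2.44$.

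The smaller summand is the adjoint module of $[\mathfrak k,\mathfrak k]$. In it, the stabilizer of $\mathbb Cv$ fixes only the line through the traceless part $D_0$ of $2C+E$. We have $|D_0|^2=10,16$ and $\langle T',D_0\rangle=(h+2)/n-4/h$. This summand therefore contributes less than $0.74$.

Hence $\alpha^2<2.84$ in both cases, and (5.1) follows. $\Box$

## 7. Proof of the Main Theorem

**Proof of Theorem 1.1.** By Cartan's classification [He78], Propositions 3.1, 3.3, 4.1, 4.2, 5.1 and 6.1–6.3 cover all irreducible symmetric spaces of noncompact type. For $X=\mathbb R$, use any $1$-Lipschitz extension.

A general $X$ is a Riemannian product of such spaces. Given extensions $F_i:\Omega_i\to X_i$, the map $F=(F_i)$ is proper on $\bigcap\Omega_i$. Fischer's determinant inequality gives $J(dF)\le\prod J(dF_i)\le1$. If $J(dF)=1$, the diagonal blocks of $dF\,dF^T$ are identities and its other blocks vanish. $\Box$

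**Proof of the Main Theorem.** Apply Theorem 1.1 to the inclusion $\partial M=\partial D\to X$. The map $F:\Omega\to X$ is proper, so its degree modulo $2$ is locally constant off $\partial D$. It changes across $\partial D$. Hence it is odd throughout either the interior or the exterior of $D$. The exterior has infinite volume and $J(dF)\le1$, so the first alternative holds. The area formula gives
$$\operatorname{Vol}D\le\int_X\#F^{-1}(x)\,dx=\int_\Omega J(dF)\le\operatorname{Vol}M .$$

Suppose that equality holds. Then $dF$ is an isometry almost everywhere, so $F$ is locally $1$-Lipschitz. If $\Omega\ne M$, some path of finite length in $\Omega$ would tend to a point outside $\Omega$. Its image would be bounded, contradicting properness. Thus $\Omega=M$ and $F(M)=D$. Almost every point of $D$ has exactly one preimage, so $F$ preserves the volume of Borel sets.

We finish with a standard argument (cf. [BI10, Lemma 9.1]). If two interior points had the same image, two disjoint small balls of equal radius would map into one ball of that radius. This contradicts preservation of volume. By invariance of domain, $F$ is therefore a homeomorphism between the interiors.

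Next, let $y'$ tend to an interior point $y$, and put $2s=d_M(y,y')$. The balls of radius $s$ about $y$ and $y'$ are disjoint. They map into the balls of radius $s$ about $F(y)$ and $F(y')$, so the latter overlap in volume $o(s^n)$. This forces $d_X(F(y),F(y'))/d_M(y,y')\to1$. Hence $F$ and its inverse preserve lengths in the interiors, and $F:M\to D$ is an isometry fixing the boundary. $\Box$
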